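# A generating set for the automorphisms of the free Burnside group of rank two

Claude

*Autonomous unpublished manuscript*

*Une partie génératrice pour les automorphismes du groupe de Burnside libre de rang deux*

**Abstract.** We describe the automorphisms of the free Burnside group of rank two and sufficiently large odd exponent. They are the products of Nielsen transformations, power maps, and two explicit families of maps involving a square root. In particular the automorphism group is finitely generated. This settles the rank two case of a problem of Ol'shanskiĭ and of a question raised by Coulon and Sela.

**Résumé.** Nous donnons une partie génératrice finie et explicite du groupe des automorphismes du groupe de Burnside libre de rang deux et d'exposant impair assez grand.

## Introduction

Let $n$ be an odd integer. The free Burnside group $\mathbf B_r(n)$ is the quotient of the free group $\mathbf F_r$ by the subgroup generated by all $n$-th powers. Novikov and Adian proved that it is infinite when $r\ge 2$ and $n$ is large [NA]. In 1982 Ol'shanskiĭ asked for a description of its automorphisms [Kou, Problem 8.53(a)].

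Atabekyan showed that the normal automorphisms are inner and that $\mathrm{Aut}(\mathbf B_r(n))$ is complete [Ata11, Ata13]. Cherepanov [Che] and Coulon [Cou13] found large families of automorphisms coming from $\mathbf F_r$. To study these, Coulon established a criterion for triviality in $\mathbf B_r(n)$ [Cou12]. With Hilion he then determined which outer automorphisms of $\mathbf F_r$ keep infinite order for all large odd $n$ [CH].

These results do not say what an arbitrary automorphism looks like. The closest result of that kind is due to Coulon and Sela [CS]. If $\Gamma$ is a one-ended torsion-free hyperbolic group with no essential root splitting, then for large odd $n$ every automorphism of $\Gamma/\Gamma^n$ comes from $\Gamma$. They point out that for free Burnside groups even the finite generation of the automorphism group is unknown. The difficulty is that roots can be extracted in a periodic group, which produces automorphisms having no counterpart in the free group.

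In this article we solve the problem in rank two. Put $B=\mathbf B_2(n)$ and let $(a,b)$ be its standard basis. If $j$ is coprime to $n$, every $w\in B$ has a unique $j$-th root $w^{1/j}$. We consider the following *moves* on pairs $(g,h)$ of elements of $B$.

- The *Nielsen moves* send $(g,h)$ to $(h,g)$, $(g^{-1},h)$ or $(g,gh)$.
- The *power moves* send $(g,h)$ to $(g^p,h)$, where $p$ is coprime to $n$.
- The *slides* are defined for $p,q\in\mathbf Z/n$ by
$$\sigma_{p,q}(g,h)=(g,\,v^{-1}h)\quad\text{with } v=(hg^qh^{-1}g^p)^{1/2},$$
$$\tau_{p,q}(g,h)=(g,\,v^{-1}hv)\quad\text{with } v=(h^qg^p)^{1/2}.$$

Applied to $(a,b)$, each move defines an endomorphism of $B$. The slides are automorphisms. Indeed, after applying $\sigma_{p,q}$ (respectively $\tau_{p,q}$), the square root needed to apply $\sigma_{-p,q}$ (respectively $\tau_{-p,q}$) is $vg^{-p}$. It follows that
$$\sigma_{-p,q}\sigma_{p,q}(g,h)=(g,hg^{-q}),\qquad \tau_{-p,q}\tau_{p,q}(g,h)=(g,h).$$
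The name refers to the crosscap slides of non-orientable surfaces [Lic]: adjoining $v$ amounts to gluing a Möbius band, through which a boundary component can be pushed.

**Theorem.** *There exists $n_0$ such that for every odd integer $n\ge n_0$, the group $\mathrm{Aut}(\mathbf B_2(n))$ is generated by the Nielsen moves, the power moves and the slides. In particular $\mathrm{Aut}(\mathbf B_2(n))$ and $\mathrm{Out}(\mathbf B_2(n))$ are finitely generated.*

The proof does not give a value for $n_0$, and we do not claim that this generating set is minimal. Higher ranks are not treated here.

Let us explain the strategy. The group $B$ is a direct limit of hyperbolic groups $G_k$. Given a basis of $B$, we apply moves and choose a lift to a suitable $G_k$ so as to minimize the length of a graph carrying it. The lift then generates a free product $H$ of two cyclic groups.

The main step is to show that the short elements of $H$ have no roots outside $H$. A measure count proves that such a root is either a root of a basis element, or the square root of a loop crossing each edge exactly twice. In both cases some moves shorten the graph. It follows that distinct translates of an $H$-orbit have small overlaps. This property passes from $G_k$ to all the later groups. It prevents $H$ from mapping onto $B$, unless $H=G_k$.

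We work in the framework of Delzant and Gromov [DG], as developed in [Cou12]. The use of minimal graphs goes back to Stallings [Sta], and to Arzhantseva–Ol'shanskiĭ [AO] and Kapovich–Weidmann [KW] in curved settings. The role of root splittings, and the use of limit trees as $n\to\infty$, come from [CS]. The measure count adapts the inequality of Gaboriau, Levitt and Paulin for independent generators [GLP]. It plays the part that the theorem of Baumslag and Steinberg [BS] plays in free groups.

**Outline of the article.** Section 1 recalls the groups $G_k$ and collects the geometric facts we need. Section 2 shows that certain short relations do not hold in $B$. In Section 3 we assume that the theorem fails and describe a minimal graph. Section 4 deals with roots, and Section 5 completes the proof.

## 1. Small cancellation theory

We write $|x-y|$ for distances and $[g]^\infty$ for the stable translation length. The *overlap* of two subsets is
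$$|Y\cap Y'|=\tfrac12\sup\{0,\ |x-y|+|x'-y'|-|x-x'|-|y-y'|\},$$
where $x,y\in Y$ and $x',y'\in Y'$. Up to an error depending only on the hyperbolicity constant, this is the greatest length along which a geodesic with endpoints in $Y$ can follow a geodesic with endpoints in $Y'$. The *cylinder* $Y_g$ of a loxodromic isometry $g$ is a small neighbourhood of the geodesics joining its fixed points at infinity.

### 1.1 General framework

Let $G_0$ be either $\mathbf F_2$ acting on its Cayley tree, or $\mathbf Z/n*\mathbf Z/n$ acting on its Bass–Serre tree. Denote this tree by $X_0$ and give its edges length $s$.

**Theorem 1.1** ([DG]; see [Cou12, §§2.2, 3.1, 3.2, 4.1] and [Cou14]). *There are absolute constants $\delta,\delta_1,\ell_0,A_0>0$ with the following property. For every large enough $r_0$ and every small enough $s$, there exist $\lambda\le r_0^{-2}$ and $\varepsilon,C>0$ such that, for all large odd $n$, there are groups $G_k$ and spaces $X_k$ as follows.*

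**(S1)** *The space $X_k$ is proper, geodesic and $\delta$-hyperbolic. The group $G_k$ acts on it properly and cocompactly, and its elementary subgroups are cyclic. Loxodromic elements have stable length at least $\varepsilon$.*

**(S2)** *There is a set $R_k$ of loxodromic elements, closed under conjugation and inversion. They are not proper powers and have stable length at most $\ell_0$. Every loxodromic element of stable length at most $\ell_0/2$ is a power of one of them. Their cylinders overlap by at most $C$, unless they generate the same subgroup. If $K_k$ is the subgroup generated by their $n$-th powers, then $G_{k+1}=G_k/K_k$. The direct limit of the $G_k$ is $B$.*

**(S3)** *Let $\dot X_k$ be obtained by gluing a hyperbolic cone of radius $r_0$ on each cylinder $Y_\rho$, $\rho\in R_k$. Then $Z_{k+1}=\dot X_k/K_k$ is $\delta_1$-hyperbolic, and $X_{k+1}$ is the rescaled space $\lambda Z_{k+1}$. For $x,y\in X_k$,*
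$$\mu(|x-y|)\le |x-y|_{\dot X_k}\le |x-y|,$$
*and $|x-y|_{\dot X_k}\le\mu(|x-y|)+1$ if $x,y$ lie in the same $Y_\rho$. Here $\mu$ is non-decreasing and subadditive, $\mu(t)\le t$, and $\mu(t)=d<2r_0$ implies $t\le\pi\sinh(d/2)$.*

**(S4)** *The stabilizer of the cone of $\rho$ in $Z_{k+1}$ is the image of $\langle\rho\rangle$, and has order $n$. Every element of finite order of $G_{k+1}$ is the image of an element of finite order or of a power of some $\rho\in R_k$.*

**(S5)** *If $g,h\in G_{k+1}$ generate a non-elementary subgroup and $g$ moves some point of $Z_{k+1}$ by at most $100\delta_1$, then their axes (the sets of points of almost minimal displacement) overlap by at most $[h]^\infty+A_0$.*

**(S6)** *(Greendlinger lemma.) If $\kappa\in K_k\setminus\{1\}$ and $x\in X_k$, then $[x,\kappa x]$ overlaps some $Y_\rho$, $\rho\in R_k$, by at least $n[\rho]^\infty-C$.*

**Remark.** In [Cou12] the initial group is torsion-free. The induction only uses the hypotheses (i)–(iv) of §4.1 there, which $\mathbf Z/n*\mathbf Z/n$ satisfies with constants independent of $n$; see also [Cou16]. Property (S5) combines [DG, Proposition 2.4.3] with the estimate of the invariant $A$ of a small cancellation quotient in [Cou14, Cou16]. That estimate does not depend on $r_0$.

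**Notation.** The letter $C$ denotes constants that may depend on $r_0$ and $s$, but not on $n$ or $k$. We assume $n$ large compared with them. The letter $L$ denotes absolute constants, and $r_0$ is large compared with these. The *base* of $Z_{k+1}$ is the image of $X_k$, and the *depth* of a point is its distance to the base. By (S3), for $x,y\in X_k$ and $d\le 2r_0$,
$$|x-y|_{Z_{k+1}}<d\ \Longrightarrow\ |x-\kappa y|\le\pi\sinh(d/2)\ \text{ for some }\kappa\in K_k.\tag{1}$$

For $\rho\in R_k$, fix $o_\rho\in Y_\rho$ and let the *height* $\theta_\rho(x)$ be an integer $t$ minimizing $|x-\rho^to_\rho|$. We use the standard properties of projections on a quasi-line. The height is coarsely Lipschitz, and $\rho^t$ shifts it by $t\pm C$. It varies by at most $C$ on the other cylinders. If $|\theta_\rho(x)-\theta_\rho(y)|\ge C$, then $[x,y]$ follows $Y_\rho$ between these heights, and
$$|x-y|=d(x,Y_\rho)+|\theta_\rho(x)-\theta_\rho(y)|\,[\rho]^\infty+d(y,Y_\rho)\pm C.\tag{2}$$
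In particular, if the heights differ by more than $n/2+C$, then one of $\rho^{\pm n}y$ is closer to $x$ than $y$ is, by more than $2$.

In these terms, (S6) says that $|\theta_\rho(\kappa x)-\theta_\rho(x)|\ge n-C$ for some $\rho$. Hence non-trivial elements of $K_k$ move every point by at least $n/C$.

### 1.2 Lifting conjugacies

Let $\mathcal E_k$ consist of the elements of finite order of $G_k$ and of the powers $\rho^t$ with $\rho\in R_k$ and $|t|<n/2$.

**Lemma 1.2.** *Two elements of $\mathcal E_k$ with the same image in $G_{k+1}$ are conjugate by an element of $K_k$. Consequently, two elements of $\mathcal E_0$ that are conjugate in $B$ are conjugate in $G_0$.*

*Proof.* The image of $\mathcal E_k$ lies in $\mathcal E_{k+1}$, so the second assertion follows from the first by descending induction.

Let $g,g'\in\mathcal E_k$ have the same image. Attach to $g$ a set $N$: its cylinder if $g$ is loxodromic, and a point moved by at most $C$ otherwise. Define $N'$ likewise. By (S6), $\mathcal E_k\cap K_k=\{1\}$, so we may assume that $g,g'\ne1$. Conjugate $g'$ by $K_k$ so that $d(N,N')$ is within $1$ of its infimum. Pick $x\in N$ and $x'\in N'$ realizing this distance. Then every height changes by at most $n/2+C$ along $[x,x']$.

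Suppose that $g\neq g'$. By (S6), some $\theta_\rho$ changes by at least $n-C$ along the path
$$gx\ \to\ x\ \to\ x'\ \to\ g'x'\ \to\ g'x .$$
The first step contributes at most $C$, or at most $n/2+C$ if $g\in\langle\rho\rangle$. The same holds for the third step and $g'$. The elements $g,g'$ cannot both belong to $\langle\rho\rangle$, since the image of $\rho$ has order $n$. Three cases remain.

If $g'\in\langle\rho\rangle$, then $x'$ is a projection of $x$ on $Y_\rho$. The second and fourth steps contribute at most $C$, and the total is too small.

If $g\in\langle\rho\rangle$, the second step contributes at most $C$, so the fourth contributes at least $n/2-C$. Since $g'x'$ is $C$-close to $N'$, formula (2) gives $|g'x'-g'x|\ge d(N,N')+\varepsilon n/2-C$. This is absurd, because the left side is $d(N,N')$.

Otherwise, both $[x',x]$ and $g'[x',x]$ follow $Y_\rho$ for at least $n/2-C$ periods. We have $|x'-g'x'|\le C$. This is clear if $N'$ is a point. If it is a cylinder, both points are close to the projection of $Y_\rho$ on $N'$, which is bounded. Thus $Y_\rho$ and $g'Y_\rho$ both follow $g'[x',x]$ for at least $n/2-C$ periods, starting at distance $d(x',Y_\rho)\pm C$ from $g'x'$. By (S2) they coincide. Hence $g'\in\langle\rho\rangle$, a contradiction. ∎

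### 1.3 Geometry of the spaces $Z_k$

In the rest of Section 1, $G_0=\mathbf F_2$. It is important that the constant in the next statement does not depend on $r_0$.

**Proposition 1.3.** *There is an absolute constant $L$ such that the following hold in $Z_k$, for every $k\ge1$.*

1. *A loxodromic element $g$ satisfies $[g]^\infty\ge1/L$ and $|gx-x|\ge2d(x,Y_g)-L$.*
2. *If $y$ lies on the boundary of the cone of $\rho\in R_{k-1}$ and $|t|\le n/2$, then $|y-\rho^ty|=\mu(|t|[\rho]^\infty_{X_{k-1}})\pm L$.*
3. *An element $g\ne1$ of finite order fixes the image $c$ of the apex of a cone of some $Z_l$, with $l\le k$. Let $N_g$ be this closed cone if $l=k$, and $\{c\}$ otherwise. Then $|gx-x|\ge2d(x,N_g)-L$.*
4. *The normalizer of a non-trivial cyclic subgroup is cyclic. Two elements that move both ends of a geodesic of length at least $L(d+1)$ by at most $d$ commute.*

*Proof.* We first make an observation. Suppose that $g$ moves a point $z$ by at most an absolute constant $d$. If $z$ has depth greater than $d$, then $g$ stabilizes the cone containing $z$. Otherwise $z$ is $d$-close to the image of some $x\in X_{k-1}$, and by (1) some lift of $g$ moves $x$ by at most $\pi\sinh(2d)$.

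(1) Suppose that $[g]^\infty\le\delta_1/m$. Then $g,\dots,g^m$ move a point on a geodesic between the fixed points of $g$ by at most $100\delta_1$. We obtain $x\in X_{k-1}$ and lifts $g_t$ of $g^t$ moving $x$ by at most $\pi\sinh(200\delta_1)$. By (S6), $g_{t+1}=g_tg_1$. Hence $[g_1]^\infty\le\pi\sinh(200\delta_1)/m$. If $m$ exceeds an absolute constant, (S2) shows that $g$ has finite order, a contradiction. The second inequality is a standard consequence of the first.

(2) The upper bound follows from (S3). For the lower bound we may assume that the distance is less than $2r_0$. By (1), some $\kappa\rho^ty$ is $C$-close to $y$ in $X_{k-1}$. Heights change by at most $n/2+C$ from $y$ to $\rho^ty$, so $\kappa=1$ by (S6). We conclude with (S3).

(3) The existence of $c$ follows from (S4). By hyperbolicity it suffices to bound the distance to $N_g$ of the points moved by at most $100\delta_1$. We argue by induction on $k$. Let $\tilde g\in\mathcal E_{k-1}$ be the lift of $g$ associated with $c$, and let $\tilde N\subset X_{k-1}$ be its cylinder or its fixed point. The induction hypothesis, item 1 and the smallness of $\lambda$ give
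$$|\tilde gx-x|\ge2d(x,\tilde N)-1\quad\text{on }X_{k-1}.$$

Suppose that a point at distance more than $L_1$ from $N_g$ is moved by at most $100\delta_1$. The geodesic from $c$ to this point is moved by at most $200\delta_1$. It leaves $N_g$ at a point $y$, and contains a point $z$ at distance $L_1$ from $y$ and from $N_g$. By Lemma 1.2, $g$ stabilizes no cone other than possibly $N_g$. So $z$ is $200\delta_1$-close to the image of a point $x$ which some lift $g'$ of $g$ moves by at most $\pi\sinh(400\delta_1)$.

By (1) we can take $x$ within $C$ of a preimage of $y$ in $\tilde N$. Using item 2 when $l=k$, we see that $\tilde g$ moves $x$ by at most $C$. Hence $g'=\tilde g$ by (S6), and $d(x,\tilde N)\le\pi\sinh(400\delta_1)+1$. This bounds $L_1$ by an absolute constant.

(4) Such a normalizer preserves a pair of points at infinity or, by item 3, a bounded set. It is therefore elementary, hence cyclic. Now let $g,h$ be as in the statement. Their commutator $u$ moves the geodesic by at most $100\delta_1$, except within $10(d+\delta_1)$ of its ends. If $L$ is large, (S5) shows that $\langle u,g\rangle$ and $\langle u,h\rangle$ are cyclic. If $u\ne1$, then $g$ and $h$ lie in its centralizer, which is cyclic. So $u=1$. ∎

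### 1.4 Subgroups with small overlaps

**Lemma 1.4.** *Let $c,c'$ be geodesics of $X_k$ along which every height changes by at most $2n/3$. Let $\bar c,\bar c'$ be geodesics of $Z_{k+1}$ joining the images of their endpoints. Suppose that a segment $I\subset\bar c$ of length $3r_0$ lies in the $10\delta_1$-neighbourhood of $\bar c'$. Then there are $p\in c$, $q\in c'$ and $\kappa\in K_k$ such that the image of $p$ is $r_0$-close to $I$ and $|p-\kappa q|\le\pi\sinh r_0$.*

*Proof.* By [Cou12, Proposition 2.12], the endpoints of $c$ are joined by an almost geodesic path of $\dot X_k$ whose radial projection to $X_k$ stays $\delta_1$-close to $c$. The proof of [Cou12, Proposition 3.3] shows that the image of this path in $Z_{k+1}$ is a local quasi-geodesic. As $r_0$ is large, this image is at Hausdorff distance at most $r_0/100$ from $\bar c$. Hence a point of $\bar c$ of depth at most $r_0/10$ is $r_0/4$-close to the image of $c$. The same holds for $c'$. Cones have diameter at most $2r_0$, so $I$ contains a point of the base. This gives $p$ and $q$ whose images are less than $r_0$ apart, and we apply (1). ∎

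**Proposition 1.5.** *Let $K\ge C$ satisfy $n\ge CK$. Let $H$ be a proper subgroup of $G_k$ and let $o\in X_k$. Assume that $|Ho\cap\gamma Ho|<K$ for every $\gamma\notin H$. Then the image of $H$ in $B$ is a proper subgroup.*

*Proof.* For $l\geq k$, let $H_l$ be the image of $H$ in $G_l$. We show by induction that the assumption on overlaps holds for $H_l$ in $X_l$.

Suppose it holds at step $l$. If some $\theta_\rho$ varies by at least $n/3$ on $H_lo$, then $|H_lo\cap\rho H_lo|\ge K$, so $\rho\in H_l$. Lift each element of $H_{l+1}$ to an element $h\in H_l$ minimizing $|o-ho|$. Then every height changes by at most $n/2+C$ along $[o,ho]$. Otherwise $\rho\in H_l$, and one of $\rho^{\pm n}h$ would be a shorter lift.

Assume that $|H_{l+1}o\cap\gamma H_{l+1}o|\ge K$. Lift the endpoints of the two geodesics involved as above. This gives geodesics $c$ and $\gamma c'$, where $c,c'$ have endpoints in $H_lo$. Apply Lemma 1.4 near both ends of the overlap. For a suitable lift of $\gamma$, we get $p,p'\in c$, $q,q'\in\gamma c'$ and $\kappa\in K_l$ with
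$$|p-q|\le C,\qquad |p'-\kappa q'|\le C,\qquad |p-p'|\ge\lambda^{-1}(K-C).$$

If $\kappa=1$, then $|H_lo\cap\gamma H_lo|\ge K$, so $\gamma\in H_l$. Otherwise (S6) gives $\rho$ such that $\theta_\rho(p')$ and $\theta_\rho(q')$ differ by at least $n-C$. Then $\theta_\rho$ varies by at least $n/2-C$ on both $c$ and $\gamma c'$. Thus $\rho\in H_l\cap\gamma H_l\gamma^{-1}$, the two orbits have infinite overlap, and again $\gamma\in H_l$. This completes the induction.

By construction, every point of $X_k$ is $1$-close to a translate of a point that $a$ and $b$ move by at most $1$. So $G_k$ is generated by elements moving $o$ by at most $3$. One of them, say $\gamma$, is not in $H$. Suppose that $\gamma\in H_{l+1}$ but $\gamma\notin H_l$. Then $\gamma=\kappa h$, where $h$ is a minimal lift and $\kappa\in K_l\setminus\{1\}$. By (S6), some height changes by at least $n-C$ along $[o,ho]$, which is impossible. Hence $\gamma\notin H_l$ for every $l$. ∎

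## 2. Short relations

Let $W=C_1*C_2$, where each $C_i$ is $\mathbf Z$ or $\mathbf Z/n$. We map $W$ to $B$ by sending the two generators to a basis. The *complexity* of an element of $W$ is its number of syllables, plus the absolute values of its exponents in the infinite factors.

For $w\in W$ and $j\ge2$, put
$$\widehat W=W*_{w=v^j}\langle v\rangle.$$
The complexity of an element of $\widehat W$ is the least total complexity of a word representing it, each letter $v^{\pm1}$ counting for $1$. If $j$ is coprime to $n$, the map $W\to B$ extends to $\widehat W$ by $v\mapsto w^{1/j}$.

**Proposition 2.1.** *For every $m$ there exists $n_1(m)$ such that the following hold for all odd $n\ge n_1(m)$.*

1. *Two elements of $W$ of complexity at most $m$ that are conjugate in $B$ are conjugate in $W$.*
2. *Let $w\in W$ have complexity at most $m$. Assume that it is neither a proper power nor conjugate into a factor. Then $w$ has order $n$ in $B$. If $j\le m$ is coprime to $n$, no non-trivial element of $\widehat W$ of complexity at most $m$ is trivial in $B$.*

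*Proof.* Since bases differ by an automorphism of $B$, we may assume that the basis is $(a,b)$. We use Theorem 1.1 for $G_0=\mathbf Z/n*\mathbf Z/n$. Take $s$ so small that all elements with at most $m$ syllables lie in $\mathcal E_0$. The constants $C$ now depend on $m$.

For large $n$, normal forms of bounded complexity are not altered by the map $W\to G_0$. So item 1 follows from Lemma 1.2. In item 2, $w$ belongs to $R_0$. It has order $n$ in $B$ by Lemma 1.2.

Consider a non-trivial element of $\widehat W$ of complexity at most $m$. By the above we may assume that it is not in $W$. It has a normal form
$$h_0v^{t_1}h_1\cdots v^{t_l}h_l,$$
where $1\le l\le m$, $0<t_i<j$, the $h_i$ have complexity at most $C$, and $h_i\notin\langle w\rangle$ for $0<i<l$. In $B$ we have $v^{t_i}=w^{e_i}$, with $je_i\equiv t_i\pmod n$ and $|e_i|<n/2$. As $j$ does not divide $t_i$, we have $|e_i|\ge n/2m$.

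Let $z=h_0w^{e_1}h_1\cdots w^{e_l}h_l\in G_0$. It traces a path in the tree made of $l$ long segments on axes of conjugates of $w$, joined by paths of length at most $C$. Consecutive axes are distinct, so they overlap by at most $C$. The path is therefore geodesic up to bounded backtracking, and the $l$ axes are pairwise distinct. Thus $z\ne1$, and every height changes by at most $n/2+C$ along the path.

By (S6), $z\ne1$ in $G_1$. The ends of each long segment lie in a common cone, so $z$ moves a point of $X_1$ by at most $C$. By (S6) again, $z$ is non-trivial in every $G_k$. ∎

## 3. Minimal frames

### 3.1 A sequence of counterexamples

Call two bases of $B$ *equivalent* if they differ by a sequence of moves. The theorem says that every basis is equivalent to $(a,b)$. Assume that this fails for arbitrarily large odd $n$.

For each integer $i\geq 1$, apply Theorem 1.1 to $G_0=\mathbf F_2$ with some $r_0\ge100i$. Let $M\ge i+1$ bound $\pi\sinh r_0$, $\lambda^{-1}$, $s^{-1}$, $\varepsilon^{-1}$ and the constants $C$ of Section 1. Choose an odd $n$, large enough for Section 1 and greater than $M^i$ and $n_1(M^i)$, for which there is a class $\mathcal C$ of bases not containing $(a,b)$.

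We omit the index $i$ and fix a non-principal ultrafilter. Limits are taken along it, and assertions hold for almost every $i$. A quantity is *moderate* if it is at most $M^c$, with $c$ independent of $i$. Proposition 2.1 thus applies to all elements of moderate complexity.

Let $Z_0$ be the Cayley tree of $\mathbf F_2$ with edges of length $i$. It has no cones, and items 1 and 4 of Proposition 1.3 hold in it.

A pair of elements of $G_k$ is *admissible* if its image in $B$ belongs to $\mathcal C$. A *frame* for such a pair $(g,h)$ consists of two things:

- a finite connected graph with fundamental group $\mathbf F_2$;
- a map from its universal cover to $Z_k$, equivariant for $a\mapsto g$, $b\mapsto h$, which sends edges to geodesics.

Its *volume* is the sum of the lengths of the edges of the graph. Changing the marking amounts to applying Nielsen moves. Erasing vertices of valence one or two does not increase the volume. So we may assume that the graph is a theta or a barbell, possibly with edges of length zero.

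Let $V_k$ be the infimum of the volumes of all frames for admissible pairs of $G_k$. We have $V_0\ge i$, and $V_k\to0$ as $k\to\infty$ by (S3). Choose $k$ with $V_k\ge i>V_{k+1}$, and put $e=V_k$.

**Lemma 3.1.** *The number $e$ is moderate.*

*Proof.* Some admissible pair of $G_{k+1}$ moves a point of $Z_{k+1}$ by at most $2i$. It does not lie in a cyclic group, so this point has depth at most $r_0/2$. The nearest point of the base is moved by less than $2r_0$. By (1), the pair has a lift moving a point of $X_k$ by at most $\pi\sinh r_0$. ∎

### 3.2 The limit tree

Fix a frame of volume at most $e+1$, and let $o$ be one of its vertices. The pointed spaces $(e^{-1}Z_k,o)$ converge to a real tree $T$. The elements of $G_k$ that move $o$ by $O(e)$ act on $T$. By Proposition 1.3(4), *two elements fixing a common non-degenerate arc of $T$ commute*.

A frame is *minimal* if its volume in $T$ is $1$. No frame for an admissible pair has volume less than $1$ in $T$.

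Let $g\ne1$ fix a point of $T$. Its centralizer is cyclic, and we choose a *preferred generator* $g_0$ for it. If $g$ stabilizes the cone of $\rho\in R_{k-1}$, we take the image of $\rho$. Otherwise any generator will do.

Let $M_g$ be the fixed set of $g_0$ in $T$. By Proposition 1.3, it is the limit of the cylinder of $g$, a single point, or the limit of a closed cone. In the last case, let $\partial M_g$ be the limit of the boundary of the cone. In the first two cases, put $\partial M_g=M_g$.

**Lemma 3.2.**

1. *The fixed set of $g$ lies in $M_g$.*
2. *A geodesic can leave $M_g$ only through $\partial M_g$. The points of $M_g\setminus\partial M_g$ are fixed only by powers of $g_0$.*
3. *If $g$ fixes a point of $\partial M_g$, then the powers of $g$ act transitively on $\partial M_g$. (The exponents may depend on $i$.)*

*Proof.* Item 1 follows from Proposition 1.3(1) and (3). For item 2, note that an element moving a point of a cone by less than its depth stabilizes this cone.

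Item 3 is clear for a point. It is also clear for a cylinder, since $[g]^\infty=o(e)$. In the case of a cone, write $g=\rho^t$ with $|t|\le n/2$. Two points of its boundary differ by some $\rho^m$, up to an absolute error. Choose a multiple of $t$ within $|t|$ of $m$. By Proposition 1.3(2) and the monotonicity of $\mu$, the remaining distance is at most the displacement of $g$ plus an absolute constant. This is $o(e)$. ∎

### 3.3 Folding

Take a minimal frame and collapse the edges that have length zero in $T$. We obtain a graph of groups $\Gamma$ with trivial edge groups, of one of the following shapes.

- There is no non-trivial vertex group, and $\Gamma$ is a theta, a rose or a barbell.
- There is one vertex group $\langle g\rangle$. A loop is attached to this vertex, either directly or at the end of a stem.
- There are two vertex groups $\langle g\rangle$ and $\langle h\rangle$, joined by an edge.

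The generator $g$ of a vertex group belongs to a basis, so it has order $n$ in $B$. Hence $g=g_0^p$ with $p$ coprime to $n$, and replacing $g$ by $g_0$ is a power move. By Lemma 3.2(1) the frame remains minimal. We always make this replacement.

**Lemma 3.3.** *Every minimal frame has the following properties.*

1. *A vertex with group $\langle g\rangle$ is sent to a point $x\in\partial M_g$, and the adjacent edges meet $M_g$ only at $x$.*
2. *Two distinct edges issuing from a vertex of the Bass–Serre tree of $\Gamma$ have no common initial arc in $T$.*

*Proof.* (1) If a single edge end is attached to the vertex and it runs inside $M_g$, we shorten the edge by sliding $x$ along it.

Otherwise the edge is a loop $[x,hx]$. Let $[x,p_1]$ and $[hp_2,hx]$ be its intersections with $M_g$ and $hM_g$. They share no arc, since $h$ does not normalize $\langle g\rangle$. Lemma 3.2(2) shows that $p_1,p_2\in\partial M_g$. By Lemma 3.2(3), $p_2=g^tp_1$ for some $t$. The pair $(g,hg^t)$ has a frame based at $p_1$, of volume $|p_1-hp_2|$. Minimality forces $p_1=p_2=x$.

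(2) Suppose that the two edges come from the same edge end of $\Gamma$. Then a non-trivial power of $g$ fixes an arc outside $M_g$, which is impossible. Suppose that they come from distinct edge ends. After a Nielsen move multiplying one end by a power of $g$ if necessary, we can fold a short initial arc. This decreases the volume. ∎

From now on we fix such a frame. Let $(g,h)$ be the admissible pair read from a maximal tree of $\Gamma$, and let $H=\langle g,h\rangle$.

The image of a reduced path of the Bass–Serre tree consists of edges and of *runs*. A run is a translate of a geodesic $[x,g^tx]$, corresponding to a passage through a vertex group. Lemma 3.3 applies to any sequence of turns. So two consecutive edges, with the run between them, form a geodesic up to an error $o(e)$ which is uniform over all turns. The edges have length at least $c_0e$, with $c_0>0$ independent of $i$.

By the local-to-global principle in hyperbolic spaces, the image of every reduced path is a quasi-geodesic lying $o(e)$-close to a geodesic. Two consequences follow.

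- $H=\langle g\rangle*\langle h\rangle$ is a group $W$ as in Section 2.
- An element of $H$ that moves $o$ by a moderate amount has moderate complexity. Here we use Proposition 1.3(1) to bound the exponents in runs along cylinders.

## 4. Roots

The goal of this section is the following statement.

**Proposition 4.1.** *If $w\in H\setminus\{1\}$ has moderate complexity, then its centralizer in $G_k$ is contained in $H$.*

This is clear if $w$ is conjugate into a vertex group, by the choice of the preferred generators. Otherwise let $\langle v\rangle$ be the centralizer, and replace $w$ by a generator of $\langle v\rangle\cap H$. Then $w=v^j$, and $w$ is not a proper power in $H$. The integer $j$ is moderate by Proposition 1.3(1).

The element $w$ has order $n$ in $B$, either by Proposition 2.1 or because it is conjugate to one of $g^{\pm1},h^{\pm1}$. Hence $j$ is coprime to $n$, and the image of $v$ in $B$ is $w^{1/j}$.

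We assume that $j\ge2$ and seek a contradiction. Represent $w$ by a cyclically reduced loop in $\Gamma$. A lift of this loop is the *axis* of $w$. Up to an error $o(e)$, the element $v$ translates along the axis by $[w]^\infty/j$.

### 4.1 An edge crossed once

**Lemma 4.2.** *The loop $w$ crosses no edge exactly once.*

*Proof.* Suppose that it crosses the edge $E$ exactly once. The complement of $E$ is connected and carries a cyclic group $\langle u\rangle$. The pair $(u,w)$ is Nielsen equivalent to $(g,h)$, so $(u,v)$ is admissible.

A period of the axis consists of a path $P$ over the complement, ending at a point $p'$, followed by a lift of $E$. The path $P$ contains at most one run. If it does, it consists of this run and of two copies of the stem (if any), and we let $p$ be the initial point of the run. Otherwise let $p$ be the initial point of $P$. In both cases $|p-p'|\ge|P|/2$, up to $o(e)$.

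Suppose that $vp$ lies on $P$. Then it is $o(e)$-close to the image of the complement of $E$. This requires an argument only when $vp$ lies in the run. In that case $vp$ is not deep in the cone of the vertex group (if there is one), because $p$ is then $o(e)$-close to the base. So Lemma 3.2(3) applies.

Suppose now that $vp$ lies beyond $p'$. Then, up to $o(e)$,
$$|p'-vp|\le\tfrac12(|P|+|E|)-|p-p'|\le\tfrac12|E|.$$

In both cases we replace $E$ by an edge of length at most $|E|/2+o(e)$ joining the complement to $vp$. This gives a frame for $(u,v)$ of volume less than $1$ in $T$, a contradiction. ∎

In particular $w$ is not conjugate into $\langle g\rangle$ or $\langle h\rangle$. So Proposition 2.1(2) applies to $\widehat W=H*_{w=v^j}\langle v\rangle$.

### 4.2 A measure count

**Lemma 4.3.** *We have $j=2$. The loop $w$ crosses each edge twice or not at all, and its runs have length zero in $T$.*

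*Proof.* Let $\ell\in(0,\infty]$ be the limit of $[w]^\infty/e$. Let $m$ be the total length in $T$ of the edges of $\Gamma$ crossed by $w$, each counted once. By Lemma 4.2, $\ell$ is at least $2m$ plus the length of the runs. It therefore suffices to prove that
$$\lim\,(1-1/j)\,\ell\le m.\tag{3}$$

Let $J$ be a segment of the axis, of finite length in $T$, such that $J$ and $vJ$ lie in a common fundamental domain for $\langle w\rangle$. Such segments exist with any finite length less than the left side of (3). We show that $|J|\le m$.

Let $\Delta$ be the disjoint union of the edges of $\Gamma$ crossed by $w$ and of the parts of runs contained in $J\cup vJ$. It is a finite union of intervals. All but finitely many points of $J\cup vJ$ have an image in $\Delta$. The map $v\colon J\to vJ$ induces finitely many partial isometries of $\Delta$, whose domains have total length $|J|$. Each is realized in $T$ by an element of $HvH$.

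Consider the graph with vertex set $\Delta$ in which each $x\in J$ gives an edge from the image of $x$ to the image of $vx$. Let $O$ be a connected component. After discarding countably many components, we may assume that $O$ avoids the endpoints of all intervals involved, and the fixed points of all orientation-reversing compositions.

Make $O$ a graph of groups by placing a copy of $\mathbf Z$ at each vertex lying in a run. Send its generator to the preferred generator that fixes this run. Reading loops in $O$ then associates to each element of $\pi_1(O)$ an element of $\widehat W$ of moderate complexity. These elements define a homomorphism, and each fixes an arc of $T$ around a lift of the base point.

*This homomorphism is injective.* Read a non-trivial reduced loop. Consecutive steps $x\to vx\to v^2x\to\cdots$ along the axis combine into a power $v^t$. We have $0<|t|<j$, because they stay in one fundamental domain. Two such blocks are separated in one of two ways.

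- The element between them is in $H$ and matches two distinct passages of the fundamental domain over the same point of an edge.
- It is a non-trivial element of a vertex group.

In neither case does it lie in $\langle w\rangle$. So we obtain a non-trivial reduced word in the amalgam $\widehat W$.

Elements fixing a common arc commute in $G_k$, hence in $B$. By Proposition 2.1(2) they commute in $\widehat W$. Thus the free group $\pi_1(O)$ is abelian. In other words, the number of independent cycles of $O$ plus the number of its vertices lying in runs is at most one. Consequently, *in every finite connected subgraph, the number of edges is at most the number of vertices not lying in runs.*

Embed $\Delta$ in the real line. Our partial isometries are restrictions of elements of a finitely generated, virtually abelian group of isometries. The equivalence relation they generate is therefore hyperfinite [CFW]. Given $\eta>0$, we can thus delete a set of edges of measure less than $\eta$ so that almost all remaining components are finite. Integrating the previous inequality over these components gives $|J|-\eta\le m$. This proves (3). ∎

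### 4.3 Quadratic loops

*Proof of Proposition 4.1.* We list the loops allowed by Lemma 4.3, up to symmetry. The loop $w$ does not go twice around a single circle, since it is not a square in $H$. It therefore crosses every edge of $\Gamma$ exactly twice. It has length $2$ in $T$, and $v$ translates its axis by $1$.

**Suppose that there is no vertex group.** In a barbell the loop is $AABCCB^{-1}$. In a theta it alternates forward and backward edges, so it is $AB^{-1}CA^{-1}BC^{-1}$ or $AB^{-1}AC^{-1}BC^{-1}$. In a rose it is a commutator of the petals, a product of their squares, or $ACAC^{-1}$. We view the first two loops of the rose as degenerate cases of the theta and of the barbell.

*Case 1: the commutator.* Choose the marking so that the edges are $[x,y]$, $[x,gy]$ and $[x,ghy]$. Then $w=hgh^{-1}g^{-1}$, and its axis passes through
$$x,\quad y,\quad g^{-1}x,\quad hy,\quad hx,\quad hgy,\quad wx.$$
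The element $v$ shifts this list by three places. Hence $r=v^{-1}h$ exchanges $x$ and $y$, while $gr$ exchanges $x$ and $gy$. The pair $(g,r)$ is obtained by the slide $\sigma_{-1,1}$, so $((gr)^2,r^2)$ is admissible. Both elements fix $x$. This gives a frame of volume zero, a contradiction.

*Case 2: the loops $AABCCB^{-1}$ and $AB^{-1}AC^{-1}BC^{-1}$.* By symmetry we may assume that $0<|A|\le|C|$. Mark the graph so that $w=g^2h^2$, where $g$ is the circle $A$ (respectively $AB^{-1}$). The pair $(g,v)$ is admissible, through $(g,h^2)$ and $(g,w)$.

The axis of $w$ contains a segment $[p,q]$ of the axis of $g$, namely $AA$ (respectively $AB^{-1}A$). Its length is $[g]^\infty+|A|\le1$. The circle of $g$, together with an edge from $q$ to $vp$, is a frame for $(g,v)$. Its volume is $[g]^\infty+1-|p-q|=1-|A|$, a contradiction.

*Case 3: the loop $ACAC^{-1}$ in a rose.* Let $x$ be the vertex and write $w=ghgh^{-1}=(gh)^2h^{-2}$. The pair $(gh,v)$ is admissible, hence so is $(\gamma,gh)$, where $\gamma=(gh)^{-1}v\ne1$. The element $v$ sends $[x,gx]$ to $gh[x,gx]$, so $\gamma$ fixes $[x,gx]$. The rose at $x$ is thus a minimal frame for $(\gamma,gh)$. Its edge $[x,ghx]$ starts with an arc of $M_\gamma$, which contradicts Lemma 3.3(1).

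**Suppose that there is one vertex group** $\langle g\rangle$, at the point $x$. The powers of $g$ occurring in $w$ fix $x$, because the runs have length zero. If the loop $h$ is crossed in opposite directions, there is no stem, as it would be crossed four times. If it is crossed twice in the same direction, we can write $w=h^2g^p$ with $g^p\neq1$, after multiplying $h$ by a power of $g$ fixing $x$.

*Case 4: $w=hg^qh^{-1}g^p$.* The midpoint of $[x,wx]$ is $hx$, so $vx=hx$. The slide $\sigma_{p,q}$ gives the admissible pair $(g,v^{-1}h)$. It fixes $x$, a contradiction.

*Case 5: $w=h^2g^p$, with a stem $[x,y]$.* The pair $(g,v)$ is admissible. The edge $[x,vx]$ has length $1$, so it gives a minimal frame. The axis arrives at $x$ along $g^{-p}[y,x]$ and leaves along $[x,y]$. Thus the two ends of the new edge have initial arcs which differ by $g^p$. This contradicts Lemma 3.3(2).

*Case 6: $w=h^2g^p$, without a stem.* The element $\gamma=h^{-1}v$ is non-trivial and fixes $[x,hx]$. It satisfies $\gamma h\gamma=hg^p$. For $h_t=\gamma^th$ we get $\gamma h_t\gamma=h_tg^p$, and therefore
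$$(h_t\gamma)^2=h_t^2g^p,\qquad h_t\gamma=h_{t-1}g^p.$$
So the images of $(g,h_t)$ and $(g,h_{t-1})$ in $B$ differ by Nielsen and power moves. All these pairs are admissible.

By Lemma 3.3(1), $\gamma$ commutes with neither $g$ nor $hgh^{-1}$. These elements fix $x$ and $hx$ respectively, so both points lie in $\partial M_\gamma$ by Lemma 3.2(2). By Lemma 3.2(3), $\gamma^thx=x$ for some $t$. Then $(g,h_t)$ fixes $x$, a contradiction.

**Suppose that there are two vertex groups**, at the ends of the edge $[x,y]$.

*Case 7: $w=h^qg^p$.* The midpoint of $[x,wx]$ is $y$, so $vx=y$. The slide $\tau_{p,q}$ gives the admissible pair $(g,v^{-1}hv)$. It fixes $x$, a contradiction.

All cases are impossible, so $j=1$. ∎

## 5. Proof of the main theorem

**Proposition 5.1.** *There is a moderate number $K$ such that $|Ho\cap\gamma Ho|<K$ in $Z_k$ for every $\gamma\in G_k\setminus H$.*

*Proof.* Suppose that the overlap is at least $K$. Then a geodesic $c$ of length $K-L$ follows, up to $o(e)$, both the image of a reduced path and the $\gamma$-translate of another one. We show that $\gamma\in H$ if $K$ is a large enough moderate number.

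*Model segments.* Take as model segments the edges of the frame, together with one more segment for each vertex group that has runs. This is a radius of its cone, or a segment of length $e$ along its cylinder.

A run in a cone follows two radii, and we break it where it passes from one to the other. We also break the paths at the ends of the edges. Any subsegment of length at most $c_0e$ without break points is $o(e)$-close to an $H$-translate of part of a model segment.

Fix a constant $0<\eta\le c_0/20$. If $r_0/e$ does not tend to zero, we also require $100\eta e\le r_0$. A window of $c$ of length $10\eta e$ contains at most three break points of each path. So it contains a segment $I$ of length $\eta e$ with none. Up to $o(e)$ we have
$$I=uI'=\gamma u'I'',$$
where $u,u'\in H$ and $I',I''$ are oriented parts of model segments. Put $\sigma=u^{-1}\gamma u'$.

Every segment of length $3r_0$ meets the base. So we can choose at least $K/(10r_0+100e)-2$ windows, pairwise at least $10e$ apart, each containing a point of the base. (For $k=0$ every point is regarded as a point of the base.)

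*The elements $\sigma$ take a moderate number of values.* Fix a constant $\eta'$ much smaller than $\eta/L$. The *state* of a window records $I'$ and $I''$ to within $\eta'e$. The number of states is moderate.

For two windows with the same state, $\sigma_1\sigma_2^{-1}$ moves both ends of $I'$ by at most $10\eta'e$. Fix the first window and let the second vary. By Proposition 1.3(4), all the resulting elements lie in one cyclic group.

If this group is infinite, Proposition 1.3(1) shows that there is a moderate number of them. If it is finite and non-trivial, Proposition 1.3(3) shows that it stabilizes a cone and that $I'$ is $6\eta'e$-close to this cone. In particular $r_0/e$ does not tend to zero. A point of the base lies within $10\eta e+o(e)$ of $I'$. So some point of the boundary of the cone lies within $11\eta e$ of $I'$. Our elements move it by at most $23\eta e\le r_0/4$. By Proposition 1.3(2) their number is again moderate.

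*Conclusion.* If $K$ is a large enough moderate number, two windows have the same state and the same element $\sigma=u_1^{-1}\gamma u_1'=u_2^{-1}\gamma u_2'$. Put
$$w=u_1^{-1}u_2,\qquad w'=u_1'^{-1}u_2'.$$
Then $w=\sigma w'\sigma^{-1}$. These elements of $H$ are non-trivial, because the windows are far apart. They move $o$ by a moderate amount, so they have moderate complexity.

By Proposition 2.1(1), $w=fw'f^{-1}$ for some $f\in H$. Thus $\sigma f^{-1}$ centralizes $w$, and it belongs to $H$ by Proposition 4.1. Hence $\sigma\in H$, and so $\gamma\in H$. ∎

*Proof of the Theorem.* The spaces $Z_k$ and $X_k$ differ by a moderate scaling factor, and $n$ exceeds every moderate quantity. By Proposition 5.1, the subgroup $H$ therefore satisfies the assumption on overlaps in Proposition 1.5. It maps onto $B$, since $(g,h)$ is admissible. Hence $H=G_k$.

So the free product $\langle g\rangle*\langle h\rangle$ is generated by $a$ and $b$. By Grushko's theorem, $(a,b)$ is Nielsen equivalent to a pair $(g^p,h^q)$ of generators of the two factors. In $B$, this pair is obtained from $(g,h)$ by power moves and Nielsen moves. Thus $(a,b)\in\mathcal C$, contrary to the choice of $\mathcal C$.

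It follows that for all large odd $n$, every basis of $B$ is equivalent to $(a,b)$. This means that the moves generate $\mathrm{Aut}(B)$. There are finitely many moves, so this group is finitely generated. ∎

**Remark.** When $n$ is prime the list can be shortened. Conjugation by a power move reduces $\sigma_{p,q}$ to $\sigma_{p/q,1}$ if $q\ne0$, and $\sigma_{p,0}$ is a product of Nielsen moves. Moreover $\tau_{p,q}$ is a product of Nielsen and power moves. This is clear for $q=0$. For $q\neq0$, the second element of the pair can be changed successively to
$$h^q,\quad v^2,\quad v,\quad vg^{-p},\quad (vg^{-p})^2,\quad v^{-1}h^qv,\quad v^{-1}hv.$$
So $\mathrm{Aut}(\mathbf B_2(n))$ is generated by the Nielsen moves, one power move and the slides $\sigma_{p,1}$.
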